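\documentclass[a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\dd}{\mathinner{\ldotp\ldotp}}
\newcommand{\SA}{\mathrm{SA}}
\newcommand{\BWT}{\mathrm{BWT}}
\newcommand{\LCE}{\mathrm{LCE}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\suc}{\mathrm{succ}}
\newcommand{\pre}{\mathrm{pred}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\lab}{\mathrm{lab}}
\newcommand{\key}{\mathrm{key}}
\newcommand{\Sy}{\mathsf{S}}
\newcommand{\R}{\mathsf{R}}
\setlist{itemsep=0ex,parsep=1pt,topsep=2pt}

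\begin{document}

\title{Run-Length BWT Construction in Optimal Time\\ and LCE Queries with One Redundant Bit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Indexes for repetitive data store the Burrows--Wheeler transform (BWT) of a text as the list of its $r$ runs of equal symbols. If the text has length $n$, is over an alphabet of size $\sigma$, and is given in packed form, then reading it and writing the runs takes $\Omega(n/\log_\sigma n+r)$ time. The known constructions miss this bound either by a factor of up to $\sqrt{\log n}$ in the first term (Kempa and Kociumaka, STOC 2019) or by a polylogarithmic factor in the second (Kempa, SODA 2019).

We give a deterministic algorithm that takes $\Oh(n/\log_\sigma n+r)$ time, which is optimal on every input. It also returns the suffix array and LCP values at the run boundaries, and hence the samples of the $r$-index. We then show that Longest Common Extension (LCE) queries need essentially no space beyond the text. In $\Oh(n/\log_\sigma n)$ time, every text can be deterministically re-encoded into $n\lceil\log\sigma\rceil+1$ bits, from which both LCE queries and access queries are answered in $\Oh(1)$ time. Earlier constant-time solutions use $\Omega(n)$ extra bits, while the solution of Prezza (ACM Trans.\ Algorithms, 2021), with $\Oh(\log n)$ extra bits, is randomized and has logarithmic query time.
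\end{abstract}

\section{Introduction}\label{sec:intro}

A text of length $n$ over an alphabet of size $\sigma$ fits in $\Oh(n/\log_\sigma n)$ machine words, so an algorithm that spends constant time per symbol may be a logarithmic factor slower than one that merely reads its input. Kempa and Kociumaka~\cite{KK19} introduced string synchronizing sets and used them to attack this gap for two basic tasks: computing the Burrows--Wheeler transform (BWT)~\cite{BW94} and answering Longest Common Extension (LCE) queries~\cite{LV88}. We return to both tasks. For the first we obtain the optimal time when the output is run-length encoded. For the second we obtain the optimal query and construction time in a space that exceeds that of the packed text by one bit.

\paragraph{BWT Construction}
The BWT lists the symbols that precede the lexicographically sorted suffixes of the text, and it is the core of the FM-index~\cite{FM05}. On repetitive data it consists of a small number $r$ of runs of equal symbols. The $r$-index of Gagie, Navarro, and Prezza~\cite{GNP20} counts and locates patterns using these runs together with the suffix array values at their ends.

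The runs can be read off the suffix array in $\Oh(n)$ time~\cite{KSB06}, and two lines of work go below this bound. Kempa and Kociumaka~\cite{KK19} compute the packed BWT in $\Oh(n\log\sigma/\sqrt{\log n})$ time if $\log\sigma\le\sqrt{\log n}$. They show that a faster algorithm would improve on the Chan--P\u{a}tra\c{s}cu bound for counting inversions~\cite{CP10}, and they later proved that even computing $r$ is as hard as a packed dictionary matching problem~\cite{KK25}. Their algorithm does not benefit from a small $r$. The algorithm of Kempa~\cite{Kem19} does, but it takes $\Oh(n/\log_\sigma n+r\,\mathrm{polylog}\,n)$ time. Conversion from the LZ77 parsing also has a polylogarithmic overhead~\cite{KK20}. If the working space is limited to $\Oh(r)$ words, then $\Oh(n+r\log r)$ time is known~\cite{NKT22}.

We compute the runs, with the suffix array values at their ends, deterministically in
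\[\Oh(n/\log_\sigma n+r)\]
time for every polynomial alphabet (Theorem~\ref{thm:bwt}). This is optimal on every input and needs no hardness assumption: the output has $r$ entries, and it determines the text, so the whole text must be read. For a binary text with $r=\Theta(n/\log n)$, for instance, the time drops from $\Oh(n/\sqrt{\log n})$ to $\Oh(n/\log n)$. The same bound follows for the irreducible LCP values and for the longest common substring problem (Corollary~\ref{cor:apps}).

We do not settle the worst-case complexity of the plain, packed BWT. When $r\ge n\log\sigma/\sqrt{\log n}$, our algorithm is no faster than that of~\cite{KK19} for this output format. Also, our working space is $\Oh(n/\log_\sigma n+r)$ words rather than $\Oh(r)$.

\paragraph{LCE Queries}
The query $\LCE(i,j)$ returns the length of the longest common prefix of the suffixes starting at $i$ and $j$. The data structure of~\cite{KK19} answers it in $\Oh(1)$ time, is built in $\Oh(n/\log_\sigma n)$ time, and takes $\Theta(n\log\sigma)$ bits on top of the text. Smaller indexes have proportionally slower queries~\cite{BGP20,KS24}, and a trade-off of this kind is unavoidable as long as the text is kept verbatim~\cite{BGK15,Kos17}. Prezza~\cite{Pre21} avoided it by overwriting the text with Karp--Rabin fingerprints. His randomized structure has $\Oh(\log n)$ redundant bits and tests substring equality in $\Oh(1)$ time, but an LCE query takes $\Oh(\log n)$ time.

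We show that $n\lceil\log\sigma\rceil+1$ bits, the text included, suffice for $\Oh(1)$-time LCE queries, with a deterministic $\Oh(n/\log_\sigma n)$-time construction (Theorem~\ref{thm:lce}). Unlike Prezza's, our construction is not in place; it uses $\Oh(n/\log_\sigma n)$ words of temporary space.

\paragraph{Our Techniques}
Following~\cite{KK19}, we sort $m=\Oh(n/\log_\sigma n)$ consistently sampled suffixes and obtain the order of the others by prepending one symbol at a time. A similar reduction underlies prefix-free parsing~\cite{BGKL19}. What remains is to compute the positional BWT~\cite{Dur14} of a matrix with $m$ rows of one word each. This is a form of wavelet tree construction, and it is the source of the factor $\sqrt{\log n}$ in~\cite{KK19}.

Our main tool is an algorithm for this problem whose time is linear in $m$ plus the number of runs. It first finds the \emph{order} of the runs without learning their lengths. Two adjacent rows stay adjacent until their next mismatch, as in the theory of irreducible LCP values~\cite{KMP09}, so it suffices to process one event per run. The lengths are ranks in a list that undergoes cut-and-paste operations, and a balanced tree would charge a logarithmic factor for them. We instead replay the operations on packed arrays of short masks that say only \emph{when} an element is cut. The masks have about $\sqrt{\log n}$ bits, as do the keys in~\cite{CP10,BGKS15,MNV16}, but the full rows are never moved, and this removes the overhead.

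The LCE structure rests on a dichotomy. A query with a short answer is resolved by comparing $\Oh(1)$ words. A long answer means that the text has a repeat, and a repeat can be replaced by a pointer. We show that the space freed in this way always suffices to index the repeated part of the text. Compressing the input to gain room is an idea known from in-place sorting~\cite{FMP07}.

\paragraph{Organization of the Paper}
Section~\ref{sec:prelim} fixes the notation and states the results that we use. Section~\ref{sec:pbwt} presents the algorithm for the positional BWT, and Section~\ref{sec:bwt} applies it to texts. Section~\ref{sec:lce}, which is independent of these two, describes the LCE structure.

\section{Preliminaries}\label{sec:prelim}

Let $T\in[0\dd\sigma)^n$ with $2\le\sigma=n^{\Oh(1)}$. We round $\sigma$ up to a power of two and assume that $n$ exceeds a suitable constant. We write $T[i\dd j)$ for $T[i]\cdots T[j-1]$ and $\per(X)$ for the shortest period of a string $X$. All algorithms are deterministic.

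\subsection{Suffix Array and BWT}

Whenever we discuss the BWT, the last symbol of $T$ is a unique smallest \emph{sentinel}. Appending one to a packed text takes $\Oh(n/\log_\sigma n)$ time. Let $T^\infty$ be the extension of $T$ to all integer positions with period $n$, and let $T_i=T^\infty[i]\,T^\infty[i+1]\cdots$. Because of the sentinel, the strings $T_1,\ldots,T_n$ are ordered like the suffixes of $T$. The \emph{suffix array} $\SA[1\dd n]$ lists the positions in this order, and $\BWT[k]=T^\infty[\SA[k]-1]$. A \emph{run} of a string is a maximal block of equal symbols, and $r$ is the number of runs of $\BWT$.

A \emph{segment} is an interval $[k\dd k']$ on which $\BWT$ is constant. We represent it by the symbol $\BWT[k]$, the length $k'-k+1$, and the values $\SA[k]$ and $\SA[k']$. Two adjacent segments with the same symbol are merged in $\Oh(1)$ time.

\subsection{Word RAM Model}

We use the word RAM with multiplication and words of $w=\Theta(\log n)$ bits. As is usual for fusion trees and deterministic dictionaries, $\Oh(1)$ constants that depend only on $w$ are available. The \emph{packed} form of $T$ uses $\log\sigma$ bits per symbol. Fragments of length $\ell$ are copied or compared in $\Oh(1+\ell/\log_\sigma n)$ time. Radix sort orders $k$ integers of $\Oh(\log n)$ bits stably in $\Oh(k+\sqrt n)$ time.

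\begin{theorem}[{\cite[Theorem 5.4]{KK19}}]\label{thm:oldlce}
A packed text can be preprocessed in $\Oh(n/\log_\sigma n)$ time so that LCE queries take $\Oh(1)$ time.
\end{theorem}

\subsection{String Synchronizing Sets}

\begin{definition}[{\cite[Definition 3.1]{KK19}}]
Let $Y$ be a string of length $N$, let $1\le\tau\le N/2$, and let $\R$ consist of the positions $i\in[1\dd N-3\tau+2]$ with $\per(Y[i\dd i+3\tau-1))\le\tau/3$. A set $\Sy\subseteq[1\dd N-2\tau+1]$ is \emph{$\tau$-synchronizing} if it has two properties.
\begin{itemize}
\item \emph{Consistency:} if $Y[i\dd i+2\tau)=Y[j\dd j+2\tau)$, then $\Sy$ contains both $i$ and $j$ or neither.
\item \emph{Density:} a position $i\in[1\dd N-3\tau+2]$ is in $\R$ exactly when $\Sy\cap[i\dd i+\tau)=\emptyset$.
\end{itemize}
\end{definition}

Let $\suc(i)$ be the least element of $\Sy\cup\{N-2\tau+2\}$ that is at least $i$.

\begin{fact}[{\cite[Fact 3.2 and Lemma 5.2]{KK19}}]\label{fct:sync}\leavevmode
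\begin{enumerate}[label=(\alph*)]
\item If $i\in\R$ and $p=\per(Y[i\dd i+3\tau-1))$, then the longest prefix of $Y[i\dd N]$ with period $p$ is $Y[i\dd\suc(i)+2\tau-1)$.
\item Suppose that $\LCE(i,j)\ge3\tau-1$, and let $u=\suc(i)-i$ and $v=\suc(j)-j$. Then $\LCE(i,j)$ equals $\min(u,v)+2\tau-1$ if $u\ne v$, and $u+\LCE(\suc(i),\suc(j))$ if $u=v$.
\end{enumerate}
\end{fact}

\begin{theorem}[\cite{KK19,EK26}]\label{thm:sync}
There is an absolute constant $c$ with the following property. Given $Y\in[0\dd\sigma)^N$ with $\sigma=N^{\Oh(1)}$ and $\tau\le N/2$, we can compute a $\tau$-synchronizing set of size at most $cN/\tau$, together with the lexicographic order of the suffixes that start at its elements, in $\Oh(N)$ time. If $Y$ is packed and $\tau=\Theta(\log_\sigma N)$, the time is $\Oh(N/\log_\sigma N)$.
\end{theorem}

The first bound combines~\cite[Proposition 8.10]{KK19} with linear-time suffix sorting~\cite{KSB06}. In the second bound, the order is computed by~\cite[Theorem 4.3]{KK19}. The set is computed by~\cite[Theorem 8.11]{KK19} if $\tau\le\frac16\log_\sigma N$, and by the algorithm of Ellert and Kociumaka~\cite{EK26} for larger $\tau$. We need the latter only in Lemma~\ref{lem:index}.

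\section{Run-Length Positional BWT}\label{sec:pbwt}

Let $A$ be a matrix over $[0\dd\sigma)$ with rows $1,\ldots,m$ and columns $0,\ldots,\ell-1$, where $m\le n$ and $\ell\log\sigma=\Oh(\log n)$. Row $a$ is given as the integer $\sum_dA[a,d]\sigma^d$. For $d\in[0\dd\ell]$, define
\[\key_d(a)=(A[a,d-1],A[a,d-2],\ldots,A[a,0],a).\]
We can encode this tuple in $\Oh(1)$ time as an $\Oh(\log n)$-bit integer, preserving the lexicographic order. Let $\pi_d$ be the list of rows sorted by $\key_d$. The \emph{positional BWT} of $A$ consists of the strings
\[C_d=A[\pi_d[1],d]\;A[\pi_d[2],d]\cdots A[\pi_d[m],d]\qquad\text{for }d\in[0\dd\ell).\]
We identify a run of $C_d$ with the corresponding sublist of $\pi_d$. Let $\rho_d$ be the number of runs of $C_d$, and let $\rho=\sum_d\rho_d$. A stable sort of $\pi_d$ by column $d$ gives $\pi_{d+1}$, which has the following consequence.

\begin{observation}\label{obs:runs}
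The list $\pi_{d+1}$ is obtained by cutting $\pi_d$ into the runs of $C_d$ and sorting these runs stably by their symbols.
\end{observation}

\subsection{Finding the Runs}

\begin{lemma}\label{lem:find}
In $\Oh(m+\rho+n^{2/3})$ time we can list, for every $d$, the first and the last row of each run of $C_d$, from left to right.
\end{lemma}
\begin{proof}
For rows $a,b$ that are consecutive in $\pi_d$, call the least $e\ge d$ with $A[a,e]\ne A[b,e]$ the \emph{expiry} of the pair $(a,b)$. It is found in $\Oh(1)$ time from the xor of the two rows. We process $d=0,1,\ldots,\ell-1$ and maintain buckets with the following invariant. Before step $d$, each bucket $e\ge d$ holds exactly the consecutive pairs of $\pi_d$ with expiry $e$, and we know the first and the last row of $\pi_d$. Pairs without an expiry are not stored. As $\pi_0=(1,\ldots,m)$, the initialization takes $\Oh(m)$ time.

Before step $d$, bucket $d$ holds the $\rho_d-1$ pairs $(a,b)$ that straddle a run boundary of $C_d$. Radix sorting them by $\key_d(a)$ puts the boundaries in left-to-right order, and so it reveals both ends of every run. We then sort the runs stably by symbol. For every two runs that are now consecutive, we pair the last row of the former with the first row of the latter, compute the expiry of this pair in $\pi_{d+1}$, and insert it into its bucket.

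By Observation~\ref{obs:runs}, every other consecutive pair of $\pi_{d+1}$ lies inside a run of $C_d$, and every pair inside a run stays consecutive. Such a pair keeps its expiry, so the invariant is restored. Step $d$ takes $\Oh(\rho_d+\sqrt n)$ time, and there are $\Oh(\log n)$ steps.
\end{proof}

\subsection{Measuring the Runs}

Let $B=\lceil\sqrt\ell\,\rceil$, so that $B^2=\Oh(\log n)$. A \emph{token} has a weight in $[1\dd2^B]$ and a \emph{mask}, which is a subset of $[0\dd B)$. A \emph{replay} starts from a sequence of tokens and runs for at most $B$ rounds $t=0,1,\ldots$. In round $t$, the sequence is cut in front of every token whose mask contains $t$, and the first token is promised to be one of them. The resulting $c_t$ blocks are then rearranged according to a given permutation of $[1\dd c_t]$.

\begin{lemma}\label{lem:replay}
After $\Oh(n^{2/3})$-time preprocessing, the total weight of every block in every round of a replay on $N$ tokens can be computed in $\Oh(N+\sum_tc_t)$ time.
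\end{lemma}
\begin{proof}
We store the current sequence as a packed array with $2B$ bits per token and read it in chunks of $q=\lfloor\log n/(4B)\rfloor$ tokens. A chunk has at most $\frac12\log n$ bits. For each possible chunk and each $t$, we precompute the prefix sums of the weights and the list of tokens whose mask contains $t$.

With these tables, one scan finds the offset and the weight of every block of round $t$ in $\Oh(N/q+c_t)$ time. Copying the blocks into a new array in the prescribed order takes the same time. Summing over at most $B$ rounds, and using $B/q=\Oh(B^2/\log n)=\Oh(1)$, gives the claim.
\end{proof}

We divide the columns into at most $B$ \emph{bands} $[d_j\dd d_{j+1})$, where $d_j=\min(jB,\ell)$. Let $Q_j$ be the set of rows that begin a run of $C_d$ for some $d$ in band $j$. Then $\sum_j|Q_j|\le\rho$, and the first row of $\pi_{d_j}$ is in $Q_j$. Cutting $\pi_{d_j}$ in front of each row of $Q_j$ gives the \emph{pieces} of band $j$.

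\begin{lemma}\label{lem:pieces}
Each piece of band $j$ is a contiguous sublist of $\pi_d$ for all $d\in[d_j\dd d_{j+1}]$, and it lies within one run of $C_d$ for all $d\in[d_j\dd d_{j+1})$.
\end{lemma}
\begin{proof}
Suppose that a piece is contiguous in $\pi_d$ for some $d$ in the band; this holds for $d=d_j$. Only its first row belongs to $Q_j$, so none of its other rows begins a run of $C_d$. Hence the piece lies within one run, and by Observation~\ref{obs:runs} it is contiguous in $\pi_{d+1}$.
\end{proof}

\paragraph{The Algorithm}
We run Lemma~\ref{lem:find} and record for each row, in an $\ell$-bit word, the columns in which it begins a run. This also gives the sets $Q_j$.

First, we compute the sizes of all pieces with one replay. It has a token of weight $1$ for each row $a$, in the order $\pi_0$, with mask $\{j:a\in Q_j\}$. For the permutation of round $j$, we radix sort $Q_j$ by $\key_{d_j}$ and by $\key_{d_{j+1}}$. By Lemma~\ref{lem:pieces}, these are the orders of the pieces before and after band $j$. By induction, the tokens are in the order $\pi_{d_j}$ at the start of round $j$, and the blocks of this round are the pieces of band $j$. The replay takes $\Oh(m+\rho)$ time.

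Second, we run one replay for each band $j$. We go through its pieces in the order $\pi_{d_j}$ and represent a piece of size $x$ with first row $a$ by $\lceil x/2^B\rceil$ consecutive tokens of total weight $x$. The first of these tokens has the mask
\[\{t\in[0\dd d_{j+1}-d_j):a\text{ begins a run of }C_{d_j+t}\},\]
and the others have empty masks. Round $t$ uses the permutation that sorts the runs of $C_{d_j+t}$ stably by symbol. By Lemma~\ref{lem:pieces} and induction, the blocks of round $t$ are the runs of $C_{d_j+t}$, and their weights are the run lengths. Band $j$ has at most $|Q_j|+m/2^B$ tokens, so these replays together take $\Oh(\rho+mB/2^B)=\Oh(\rho+m)$ time.

\begin{theorem}\label{thm:pbwt}
In $\Oh(m+\rho+n^{2/3})$ time we can list the runs of all strings $C_d$ from left to right, each with its symbol, its length, and its first and last row.
\end{theorem}

\section{BWT Construction}\label{sec:bwt}

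Let $\tau=\lfloor\frac1{10}\log_\sigma n\rfloor$. If $\tau=0$, then $n=\Oh(n/\log_\sigma n)$, and we can afford the whole suffix array~\cite{KSB06}. Assume therefore that $\tau\ge1$. Our goal is to cover the BWT, from left to right, with $\Oh(n/\tau+r)$ segments.

We apply Theorem~\ref{thm:sync} to $TT$, keep the selected positions in $[1\dd n]$, and extend this set with period $n$ to a set $\Sy$ of integers, called \emph{samples}. We use $\R$ and $\suc$ for $T^\infty$ in the obvious way. Every fragment of $T^\infty$ of length at most $4\tau$ occurs in $TT$ at a position in $[1\dd n]$, so consistency and density hold for $T^\infty$. A fragment with a period $p<n$ and length at least $2p$ does not contain the sentinel, so Fact~\ref{fct:sync}(a) holds for $T^\infty$ as well. The suffixes of $TT$ that start in $[1\dd n]$ are ordered like the strings $T_i$. Thus we know the \emph{rank} of each sample $s$, meaning the rank of $T_s$ among the samples. Positions are stored and counted modulo $n$.

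\subsection{Labels}

For a position $i$, let $\dist(i)=\suc(i)-i$, and let $\pre(i)$ be the largest sample strictly below $i$. Put $\Lambda=\tau\lceil\log n\rceil^2$. We call $i$ \emph{near} if $\dist(i)<\Lambda$ and \emph{far} otherwise. Its \emph{label} is
\[\lab(i)=\begin{cases}T^\infty[i\dd i+\dist(i)+2\tau)&\text{if $i$ is near,}\\ T^\infty[i\dd i+\Lambda+2\tau-1)&\text{if $i$ is far.}\end{cases}\]
Labels extend the distinguishing prefixes of~\cite{KK19}, which correspond to the case $\dist(i)<\tau$.

\begin{lemma}\label{lem:labels}\leavevmode
\begin{enumerate}[label=\rm(\arabic*)]
\item If $\lab(i)$ is a prefix of $T_j$, then $\lab(j)=\lab(i)$. Moreover, either both positions are far or $\dist(j)=\dist(i)$.
\item A label is determined by its first $3\tau-1$ symbols, its length, and its last symbol. In particular, there are $\Oh(n^{0.3}\log^3n)$ distinct labels.
\end{enumerate}
\end{lemma}
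\begin{proof}
(1) If $i$ is near, then its label contains the length-$2\tau$ windows at offsets $0,\ldots,\dist(i)$. If $i$ is far, then it contains those at offsets $0,\ldots,\Lambda-1$. By consistency, $j$ has samples at the same ones of these offsets as $i$.

(2) If the label is longer than $3\tau-1$, then $\dist(i)\ge\tau$, so $i\in\R$. By Fact~\ref{fct:sync}(a), the label without its last symbol has the shortest period of its first $3\tau-1$ symbols as a period. Hence there are at most $\sigma^{3\tau}(\Lambda+2\tau)$ labels.
\end{proof}

By (1), no label is a proper prefix of another. The positions with label $X$ therefore form an interval of $\SA$, which we call the \emph{range} of $X$, and the ranges are ordered like their labels. By (2), labels can serve as indices of a table, and all the distinct labels that we meet can be written out and sorted in $\Oh(\sqrt n)$ time. It remains to cover each range with segments.

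\subsection{Near Positions}

An \emph{anchor} is a near position $x$ such that $\tau$ divides $\dist(x)$. There are $m\le|\Sy\cap[1\dd n]|+n/\tau=\Oh(n/\tau)$ anchors, and one scan of the samples lists them. Two anchors with the same label are ordered like their successors. One radix sort, by label and then by the rank of $\suc(x)$, thus arranges the anchors as $x_1,\ldots,x_m$ with $T_{x_1}\prec\cdots\prec T_{x_m}$.

Let $g_a=\min(\tau,\,x_a-\pre(x_a))$. We define a matrix with $m$ rows and $\tau$ columns by
\[A[a,d]=\begin{cases}T^\infty[x_a-d-1]&\text{if }d<g_a,\\0&\text{otherwise.}\end{cases}\]
Each row is built in $\Oh(1)$ time with a table that reverses strings of length $\tau$. Row $a$ is \emph{live} in column $d$ if $d<g_a$ and \emph{dead} otherwise. The rows that share the tuple $(A[a,d-1],\ldots,A[a,0],\lab(x_a))$ form a \emph{class} of column $d$. All columns together have at most $\tau\sigma^\tau\cdot\Oh(n^{0.3}\log^3n)=\Oh(\sqrt n)$ classes.

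\begin{lemma}\label{lem:classes}\leavevmode
\begin{enumerate}[label=\rm(\arabic*)]
\item The classes of column $d$ are intervals of $\pi_d$, ordered by their tuples, and the rows within a class appear in increasing order.
\item The rows of a class are all live or all dead.
\item The live classes of all columns correspond one-to-one to the labels of near positions. If a live class of column $d$ corresponds to $X$, then the positions $x_a-d$ of its rows form the range of $X$, in the same order. On this class, $C_d$ equals the corresponding part of $\BWT$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) This follows from the definition of $\key_d$, because $\lab(x_a)$ is non-decreasing in $a$.

(2) Suppose that a class of column $d$ has a dead row $a$ and a live row $b$. Then $g=g_a\le d<\tau$, so $x_a-g$ is a sample. The first $g$ entries of both rows are text symbols, and labels have at least $2\tau$ symbols. Therefore $T^\infty[x_a-g\dd x_a+2\tau)=T^\infty[x_b-g\dd x_b+2\tau)$. By consistency, $x_b-g$ is a sample, so $g_b\le g\le d$. This contradicts the assumption that $b$ is live.

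(3) If $a$ is live in column $d$, then $[x_a-d\dd x_a)$ contains no sample, and so
\[\dist(x_a-d)=\dist(x_a)+d\le\Lambda-\tau+d<\Lambda.\]
Thus $x_a-d$ is near, and its label $A[a,d-1]\cdots A[a,0]\cdot\lab(x_a)$ depends only on the class. Conversely, let $i$ be near and let $d=\dist(i)\bmod\tau$. Then $i+d$ is an anchor $x_a$, and $a$ is live in column $d$. The label of $i$ determines $\dist(i)$, hence $d$, and hence the class. This gives the correspondence.

Within a live class, the strings $T_{x_a-d}$ share their first $d$ symbols, so they are ordered like the strings $T_{x_a}$, that is, by $a$. Finally, $A[a,d]$ is the symbol that precedes position $x_a-d$.
\end{proof}

\begin{lemma}\label{lem:rho}
The positional BWT of $A$ has $\rho\le r+\Oh(\sqrt n)$ runs.
\end{lemma}
\begin{proof}
On a dead class, $C_d$ is constant. By Lemma~\ref{lem:classes}(3), the run boundaries inside live classes are pairwise distinct run boundaries of $\BWT$. Every other run begins at the first row of a class.
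\end{proof}

\paragraph{The Algorithm}
We apply Theorem~\ref{thm:pbwt} to $A$, which takes $\Oh(n/\tau+r)$ time by Lemma~\ref{lem:rho}. Next, we use a table to group the rows by their full contents and by $\lab(x_a)$, and we record the size and the smallest and largest row of each group. There are $\Oh(n^{0.4}\log^3n)$ groups, and each class is a union of groups. In $\Oh(\sqrt n)$ further time, we therefore obtain, for every class, its interval in $\pi_d$, its first and last row, and whether it is live.

We cut the runs of $C_d$ at the class boundaries; the rows on both sides of each cut are known. We discard the dead classes and replace each row $a$ by the position $x_a-d$. By Lemma~\ref{lem:classes}(3), this covers the ranges of all near positions with $\Oh(r+\sqrt n)$ segments.

\subsection{Far Positions}

The far positions with successor $s$ form the interval $(\pre(s)\dd s-\Lambda]$, which we call a \emph{gap} if it is non-empty. There are at most $n/\Lambda$ gaps. Let $e=s+2\tau-1$. By Fact~\ref{fct:sync}(a), the fragment $T^\infty(\pre(s)\dd e)$ has a shortest period $p\le\tau/3$, and $T^\infty[e]\ne T^\infty[e-p]$. We compute $p$ in $\Oh(\tau)$ time from the first $3\tau-1$ symbols of this fragment. The positions of the gap have \emph{type} $-$ if $T^\infty[e]<T^\infty[e-p]$, and type $+$ otherwise. They are ordered as in~\cite{KK19}.

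\begin{lemma}\label{lem:far}
In the range of a label $X$ of far positions, type $-$ comes before type $+$. Positions of type $-$ are sorted by increasing $\dist$, and positions of type $+$ by decreasing $\dist$. Ties are resolved by the rank of the successor.
\end{lemma}
\begin{proof}
Let $i$ and $j$ have label $X$. The strings $T_i$ and $T_j$ follow the same infinite periodic string, and they leave it after $\dist(i)+2\tau-1$ and $\dist(j)+2\tau-1$ symbols, respectively. If $\dist(i)<\dist(j)$, then $T_i\prec T_j$ exactly when $i$ has type $-$. If the distances are equal and the types differ, then the position of type $-$ comes first. Finally, equal distances imply that $T_i$ and $T_j$ agree up to the successors, whose order then decides the comparison.
\end{proof}

Two positions of a gap have the same label exactly when they are congruent modulo $p$, since $p$ is the shortest period. We call such a residue class a \emph{ladder}. It consists of the \emph{rungs} $s-u-kp$ for $k\in[0\dd h)$, where $u\in[\Lambda\dd\Lambda+p)$ is its \emph{offset} and $h$ is its \emph{height}. There are at most $\tau n/\Lambda=\Oh(n/\log^2n)$ ladders, and we group them by label and type. If the label is $X$, then $p=\per(X)$, and by periodicity every rung with $k<h-1$ is preceded in the text by $X[p]$.

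\paragraph{The Algorithm}
Consider the ladders with label $X$ and type $-$, and sort them by offset and then by the rank of $s$. Let \emph{layer} $k$ be the list of the $k$th rungs of the ladders with $h>k$, in this order. The $k$th rung has distance $u+kp$, and offsets differ by less than $p$. By Lemma~\ref{lem:far}, the part of type $-$ of the range of $X$ is therefore the concatenation of layers $0,1,2,\ldots$.

We keep the sorted ladders in a balanced tree with rank and select, and we go through their distinct heights in increasing order. Let $h$ be the current height and $h'$ the previous one, with $h'=0$ at first. The tree holds the ladders of height at least $h$.
\begin{enumerate}
\item Layers $h',\ldots,h-2$, if there are any, contain no last rung. Together they form one segment with symbol $X[p]$. Its length and its ends follow from the size of the tree and its first and last ladder.
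\item Layer $h-1$ contains the last rungs of the $y$ ladders of height $h$. Each of these rungs forms a segment of its own, whose symbol we read from the text. The rest of the layer forms at most $y+1$ segments with symbol $X[p]$. We find all lengths and ends with $\Oh(y)$ rank and select queries.
\item We delete the ladders of height $h$ from the tree.
\end{enumerate}
For type $+$, we sort by offset and then by \emph{decreasing} rank. The same procedure then produces the part of type $+$ in reverse order. Each ladder accounts for $\Oh(1)$ segments and $\Oh(\log n)$ time, so the far positions take $\Oh(n/\log n)$ time in total.

\subsection{The Complete Construction}

We concatenate the segments of all ranges in the order of their labels and merge adjacent segments with equal symbols. The segments that remain are the runs.

\begin{theorem}\label{thm:bwt}
Given the packed representation of a text $T\in[0\dd\sigma)^n$ with $\sigma=n^{\Oh(1)}$, we can compute the $r$ runs of its BWT, each with its symbol, its length, and the suffix array values at its two ends, deterministically in $\Oh(n/\log_\sigma n+r)$ time.
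\end{theorem}

\begin{corollary}\label{cor:apps}
The following can be computed in $\Oh(n/\log_\sigma n+r)$ time:
\begin{enumerate}[label=\rm(\alph*)]
\item the packed BWT;
\item the irreducible LCP values, that is, $\LCE(\SA[k-1],\SA[k])$ for all $k>1$ with $\BWT[k-1]\ne\BWT[k]$;
\item a longest repeated substring of $T$;
\item a longest common substring of $X$ and $Y$, where $T=X\#Y\$$ for a fresh separator $\#$ and the sentinel $\$$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (a), we write each run a word at a time. For (b), we use Theorem~\ref{thm:oldlce}. In (c) and (d), the optimum is the LCE of two suffixes that are adjacent in $\SA$; in (d), one of them starts in $X$ and the other in $Y$. If they were preceded by the same symbol, then prepending it would give a longer solution. So the optimum is among the values in (b).
\end{proof}

\section{Data Structure for LCE Queries}\label{sec:lce}

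In this section, $T$ needs no sentinel. Let $\tau=\max(1,\lfloor\frac1{10}\log_\sigma n\rfloor)$, so that $\tau\log\sigma=\Theta(\log n)$, and let $b=C\tau$ for an integer constant $C$ to be fixed at the end. The constants hidden in time bounds may depend on $C$. Those hidden in the size bounds of stored components \emph{do not}. We divide $T$ into \emph{blocks} of length $b$, of which the last may be shorter, and we name each block by its starting position.

\subsection{Redundant Blocks}

We build the structure of Theorem~\ref{thm:oldlce} and a $\tau$-synchronizing set $\Sy$ of $T$ with its suffixes sorted. Both are used only during the construction. Consider a block $x$ with $x+3b\le n+1$, and let $s=\suc(x)$. The block is \emph{redundant} if one of the following holds:
\begin{itemize}
\item $s\ge x+b$; or
\item $s<x+b$, and $\LCE(s,s')\ge x+3b-s$ for one of the at most two neighbors $s'$ of $s$ in the sorted order of $\Sy$.
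\end{itemize}
Let $K$ be the number of redundant blocks. We find them all in $\Oh(n/\tau)$ time.

\begin{lemma}\label{lem:red}\leavevmode
\begin{enumerate}[label=\rm(\arabic*)]
\item If $x$ is a block and $T[x\dd x+3b)$ also occurs at some $x'\ne x$, then $x$ is redundant.
\item A redundant block can be rebuilt in $\Oh(1)$ time from a \emph{recipe} of $\Oh(\log n)$ bits and at most two other blocks, called its \emph{sources}. All recipes can be computed in $\Oh(n/\tau)$ time.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Assume that $s<x+b$. Then $s+2\tau\le x+3b$, so $s+x'-x\in\Sy$ by consistency. This position shares $x+3b-s$ symbols with $s$, and hence so does a neighbor of $s$.

(2) Let $y=\min(s,x+b)$. The recipe stores $y-x$ and describes $T[x\dd y)$ and $T[y\dd x+b)$ separately.

If $s-x<\tau$, we store $T[x\dd y)$ explicitly. Otherwise $x\in\R$, and by Fact~\ref{fct:sync}(a) the fragment $T[x\dd y)$ has the period $p=\per(T[x\dd x+3\tau-1))\le\tau/3$. This case requires $\tau\ge3$, so we can find $p$ in a table with $\sigma^{3\tau-1}\le n^{0.3}$ entries. We store $q$ and $T[x\dd x+q)$, where $q$ is the largest multiple of $p$ with $q\le\tau$. As $q>\tau/2$, concatenating $\Oh(1)$ copies restores $T[x\dd y)$.

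If $y<x+b$, then $y=s$, and we store the position of an occurrence of $T[s\dd x+b)$ that is disjoint from the block. It overlaps at most two blocks, and these are the sources. Let $s'$ be the neighbor from the definition. If $|s-s'|\ge b$, then the occurrence at $s'$ will do. Otherwise $T[s\dd x+3b)$ has the period $|s-s'|$, and we take the occurrence at $s+q'$, where $q'\in[b\dd2b)$ is a multiple of this period.
\end{proof}

Join each redundant block to those of its sources that are redundant. Each vertex of this graph contributes at most two edges, so every subgraph has a vertex of degree at most $4$. In $\Oh(K)$ time we can thus color the graph with five colors and take a largest color class $F$. Then $|F|\ge K/5$, and no block of $F$ has a source in $F$.

Let $U$ be the set of blocks that meet $[x-b\dd x+4b)$ for some redundant block $x$. Let $Y$ be their concatenation in text order, so that $|Y|\le5Kb$. A position $i$ that lies in a block of $U$ corresponds to a position $i'$ of $Y$.

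\begin{lemma}\label{lem:cover}
If $i\ne j$ and $\LCE_T(i,j)\ge4b$, then $i$ and $j$ lie in blocks of $U$, and $\LCE_T(i,j)=\LCE_Y(i',j')$.
\end{lemma}
\begin{proof}
Let $\ell=\LCE_T(i,j)$. By Lemma~\ref{lem:red}(1), every block $x$ with $i\le x$ and $x+3b\le i+\ell$ is redundant. Such blocks exist. The first has $x<i+b$, and the last has $x+4b>i+\ell$. Therefore all of $[i\dd i+\ell]\cap[1\dd n]$ lies in blocks of $U$, and the same is true for $j$. So $Y$ contains both matching fragments, followed by the same mismatch. If one of the fragments ends at the end of $T$ instead, then its copy ends at the end of $Y$.
\end{proof}

\subsection{Indexing the Repeated Part}

\begin{lemma}\label{lem:index}
Let $K\ge1$. In $\Oh(n/\log_\sigma n)$ time we can build an index of $\Oh(K)$ words that answers LCE queries on $Y$ in $\Oh(1)$ time, provided that any $\Oh(b)$ consecutive symbols of $Y$ can be retrieved in $\Oh(1)$ time.
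\end{lemma}
\begin{proof}
Let $N=|Y|$, and note that $N\ge3b$. We compute a $b$-synchronizing set $\Sy'$ of $Y$ of size at most $cN/b\le5cK$, the order of its suffixes, and the LCE values of the neighbors in this order. If $N\ge n/\log^2n$, then $b=\Theta(\log_\sigma N)$, and Theorems~\ref{thm:oldlce} and~\ref{thm:sync} do this in $\Oh(n/\log_\sigma n)$ time. Otherwise, we rename the symbols by sorting and use the linear-time versions, which takes $\Oh(N\log N)=\Oh(n/\log n)$ time.

The index stores $\Sy'$, the ranks of its suffixes, and a linear-size range minimum structure~\cite{BFP05} on the LCE values of neighbors. These answer LCE queries between elements of $\Sy'$ in $\Oh(1)$ time. To compute $\suc$, we split $[1\dd N]$ into intervals of length $b$. For each interval, we store a fusion tree~\cite{PT14} on its elements of $\Sy'$ and a pointer to the first element of $\Sy'$ beyond it. A tree has at most $b=\Oh(w)$ keys, so it has linear size, is built in linear time, and is searched in $\Oh(1)$ time.

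To answer a query with $i\ne j$, we first compare $3b-1$ symbols directly. If they all match, we apply Fact~\ref{fct:sync}(b) with $b$ in place of $\tau$. This either gives the answer or reduces the query to $\LCE(\suc(i),\suc(j))$. If one of the successors is the artificial element $N-2b+2$, then its suffix has only $2b-1$ symbols, and we compare directly. Otherwise, we use the range minimum structure.
\end{proof}

\subsection{The Encoding}

If $K=0$, we store $T$ unchanged and set the extra bit to $0$. By Lemma~\ref{lem:cover}, every query with $i\ne j$ then has an answer below $4b$, which we find by direct comparison.

If $K\ge1$, we set the extra bit to $1$. Let $f=|F|\ge1$, and view the packed text as a sequence of slots, one for each block. We erase the blocks of $F$. The number of blocks that remain in the first $f$ slots equals the number of empty slots beyond them, so we can move the former into the latter. The last block, which may be shorter, is not involved. The first $f$ slots are now free. They are to hold the following components, preceded by a header of $\Oh(1)$ words that locates them:
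\begin{enumerate}
\item the index of Lemma~\ref{lem:index} and the sorted list of the blocks of $U$;
\item a dictionary with $\Oh(K)$ keys that gives the recipe of each block of $F$, the new slot of each moved block, and the rank in $U$ of each block of $U$.
\end{enumerate}
The dictionary takes $\Oh(K)$ words and has $\Oh(1)$ query time. If $K\le n/(b\log n)$, we build it in $\Oh(K\log K)=\Oh(n/b)$ time with the algorithm of Hagerup, Miltersen, and Pagh~\cite{HMP01}. Otherwise, there are only $\Oh(K\log n)$ blocks, and we use a bitvector over the blocks with rank support~\cite{BGKS15,MNV16}.

Since $K\le5f$, the components take at most $c'f\log n$ bits, where $c'$ does not depend on $C$. The free slots have $fb\log\sigma\ge\frac1{20}Cf\log n$ bits. Everything fits if we choose $C\ge20c'$.

\paragraph{Queries}
To read a block, we look it up in the dictionary. A block outside $F$ is in its own slot or in the recorded one. A block of $F$ is rebuilt from its recipe and its sources, which are outside $F$. So any $\Oh(b)$ consecutive symbols of $T$ are retrieved in $\Oh(1)$ time, and the list of the blocks of $U$ gives the same for $Y$.

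To answer $\LCE(i,j)$ for $i\ne j$, we compare $4b$ symbols directly. If they all match, we obtain $i'$ and $j'$ from the dictionary and query the index for $\LCE_Y(i',j')$. This is the correct answer by Lemma~\ref{lem:cover}.

\begin{theorem}\label{thm:lce}
Given the packed representation of a text $T\in[0\dd\sigma)^n$ with $\sigma=n^{\Oh(1)}$, we can deterministically compute, in $\Oh(n/\log_\sigma n)$ time, an encoding of $T$ that takes $n\lceil\log\sigma\rceil+1$ bits. Given this encoding and the values $n$ and $\sigma$, any LCE query can be answered, and any $\Oh(\log_\sigma n)$ consecutive symbols of $T$ can be retrieved, in $\Oh(1)$ time.
\end{theorem}

\end{document}
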